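# Optimal Online ORAM with Perfect Security via Read-Once Search Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Oblivious RAM* (ORAM) lets a program use an untrusted memory without revealing which locations it accesses. Every online ORAM for $N$ words with small private memory has overhead $\Omega(\log N)$. This bound is attained under cryptographic assumptions. With perfect security, logarithmic overhead was known only offline, and the best online bound was $O(\log^3 N/\log\log N)$.

We construct a perfectly secure online ORAM with optimal overhead $O(\log N)$, expected and amortized. It uses a constant number of private words and works for every word size of at least $\log^{2+\varepsilon}N$ bits. The main ingredient is a deterministic search tree that never reads a memory cell twice and takes the place of the recursive position map.

With a private memory of $N^\delta$ words, the overhead is optimal for words of $\log^{1+\varepsilon}N$ bits, and it is $O(\log^{1+\varepsilon}N)$ for words of $\Theta(\log N)$ bits. Here $\varepsilon,\delta>0$ are arbitrarily small constants.

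## 1 Introduction

An ORAM, as defined by Goldreich and Ostrovsky [10], simulates an array so that the physical memory accesses say nothing about the logical ones. The strongest form of this guarantee is *perfect security*: the simulation never errs, and its access pattern has exactly the same distribution for all inputs of the same length.

Thießen and Vahrenhold [18] achieved perfect security with logarithmic overhead in the *offline* setting, where all addresses are given in advance. A general program computes its addresses as it runs and needs an *online* ORAM. In that setting, the upper and lower bounds for perfect security have been almost two logarithmic factors apart. We close this gap for words of polylogarithmic size.

The obstacle is finding the data. An ORAM keeps its blocks at secret random positions, and without a pseudorandom function these positions must be stored. Known constructions store them in a smaller ORAM, recursively. For any polylogarithmic word size, the recursion has depth $\Omega(\log N/\log\log N)$, and a typical depth costs a logarithmic number of probes. We replace the whole recursion by one search tree.

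### 1.1 Model and Security Definition

The memory consists of words of $w\ge 2\log N$ bits. The algorithm has a private memory and unbiased private coins, but no random oracle. A *probe* reads or writes one word of the memory. The adversary observes the address and the type of each probe.

**Definition 1 (Online ORAM with Perfect Security).** An online ORAM maintains an array of $N$ words under operations $\mathrm{Read}(x)$ and $\mathrm{Write}(x,v)$, completing each operation before it receives the next. It is *perfectly secure* if its answers are always correct and any two operation sequences of equal length yield identically distributed probe sequences.

The *overhead* is the expected number of probes per operation, amortized over at least $N$ operations and including the setup. As usual for this measure, computation inside the private memory is not charged.

### 1.2 Previous Work

| security | overhead | word size | private words | |
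|---|---|---|---|---|
| computational | $O(\log N)$ | $\Omega(\log N)$ | $O(1)$ | [3] |
| statistical | $O(\log^2N)$ | $\Omega(\log N)$ | $O(1)$ | [6, 19] |
| statistical | $O(\log N)$ | $N^{\Omega(1)}$ | $O(1)$ | [6, 19] |
| perfect | $O(\log^3N)$ | $\Omega(\log N)$ | $O(1)$ | [5, 9] |
| perfect | $O(\log^3N/\log\log N)$ | $\Omega(\log N)$ | $O(1)$ | [7] |
| perfect | $O(\log N)$ | $\Omega(\log^{2+\varepsilon}N)$ | $O(1)$ | **new** |
| perfect | $O(\log N)$ | $\Omega(\log^{1+\varepsilon}N)$ | $N^\delta$ | **new** |
| perfect | $O(\log^{1+\varepsilon}N)$ | $\Omega(\log N)$ | $N^\delta$ | **new** |

*Table 1: Online ORAMs. The statistical bounds omit an $\omega(1)$ factor needed for negligible error.*

**Lower bound.** Larsen and Nielsen [14] prove that an online ORAM with $M$ private words has overhead $\Omega(\log(N/M))$. Their bound holds for large words and even for computational security. The $O(\log N)$ entries of Table 1 are therefore optimal.

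**Perfect security.** Damgård, Meldgaard and Nielsen [9] gave the first construction with polylogarithmic overhead. Chan, Nayak and Shi [5] simplified it, and Chan, Shi, Lin and Nayak [7] saved a factor of $\log\log N$. These constructions follow pointers through randomly permuted tables whose cells are read at most once. Our security argument rests on the same principle.

**Statistical security.** Tree-based ORAMs [6, 17, 19] reach logarithmic overhead for polynomially large words. For blocks of $\Omega(\log^2N)$ bits, they also reach a logarithmic blow-up in the number of *bits* transferred, provided the position map can be accessed in smaller units. Goodrich [11] uses a B-tree to exploit large messages. We know of no earlier ORAM with $O(\log N)$ probes, constant private memory and polylogarithmic word size, even with statistical security.

### 1.3 Contributions

- We give a deterministic search structure that reads no cell twice. Amortized per access, it reads $O(\log N)$ cells and passes $O(\log^{1+\varepsilon}N)$ short records through sorting (Section 2 and Section 3.1).
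- From it we obtain a perfectly secure online ORAM with $O(1)$ private words and overhead $O(\log N+\log^{3+\varepsilon}N/w)$ (Theorem 8).
- With $N^\delta$ private words, the overhead becomes $O(\log N+\log^{2+\varepsilon}N/w)$ (Theorem 9).

We do not reach the lower bound for $w=\Theta(\log N)$.

## 2 Read-Once Search Trees from Lazy Splitting

The structure in this section is deterministic and does not yet hide anything. It looks up and replaces the values of the *keys* $0,\dots,N-1$, where $N=2^h$, without reading any cell twice.

Consider a search tree with levels $0,\dots,h-1$, numbered from the roots, in which level $i$ is rebuilt after every $2^i$ accesses. A search uses up the nodes on its path. The subtrees hanging off the path are intact, so the next rebuild can place new nodes above them. This already avoids repeated reads. However, every access creates $\Theta(h)$ pointers, and each of them is carried through up to $h$ rebuilds.

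We therefore split paths lazily. Every node gets a constant number of spare copies. We cut a used path into a few segments and keep two pointers per segment, one for the subtrees on its left and one for those on its right. A later search reaches these subtrees through spare copies. It cuts the part it uses into much shorter segments, so no node is used often. One search may meet many old segments, and a recursion over bands of levels limits how far the resulting pointers are carried.

**Comparison with earlier structures.** Guiding a search through geometrically growing levels is the idea of fractional cascading [8] and of the lookahead array [4]. Trading stored checkpoints against repeated traversals is classical as well [12]. Read-once pointer structures occur in [2, 20], where every node access is served by a tree-based ORAM at logarithmic cost. Here a node access will take $O(1)$ probes.

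### 2.1 Indexes and Their Invariants

Accesses are numbered $t=1,\dots,N$. After access $N$, everything is rebuilt and the clock is reset to $0$. Let $\nu(t)$ be the largest $i$ such that $2^i$ divides $t$.

An *item* consists of a nonempty interval of keys and a value. A *search forest* is an ordered forest with the following properties:

- Every node $u$ has a nonempty interval $I(u)$, and the leaves are items.
- The intervals of the roots partition the keys.
- An inner node has at most four children, whose intervals partition its own.
- Every inner node has a *level*, and levels strictly increase along each path from a root.

A node is *hit* by a list $X$ of keys if its interval contains a key of $X$.

Fix a constant integer $r\ge1$ and put
$$F=\lceil h^{1/r}\rceil,\qquad \varphi=12rF^2 .$$
For $0\le k\le r$, a *tier-$k$ band* is a nonempty set of levels $[a,a+F^k)\cap[0,h)$ where $F^k$ divides $a$. A tier-$0$ band is a single level, and $[0,h)$ is the only tier-$r$ band.

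Every band $[a,b)$ has an *index*. It maintains a search forest whose inner nodes have levels in $[a,b)$ and whose roots have level $a$. It treats the values of its items as opaque and supports two operations.

- **Build$(\Lambda)$** is called at time $0$, and after access $t$ whenever $\nu(t)\ge b$. The items in $\Lambda$ partition the keys and become the leaves.
- **Advance$(X,\Lambda)$** is called after access $t$ whenever $a\le\nu(t)<b$. The list $X$ contains the keys of the last $2^a$ accesses. The items in $\Lambda$ partition each leaf hit by $X$ and cover no other keys. They replace those leaves.

The $2^a$ accesses between two consecutive calls form a *period*, during which the forest does not change.

Only tier-$0$ indexes store nodes explicitly, and we call these *stored nodes*. Every inner node of a tier-$k$ index has a *name* $(v,s)$. Here $v$ is a current stored node of the same level, and $s$ is a string of $k$ symbols from an alphabet of size $2r$. Section 3 assigns one memory cell to each name.

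**Lemma 2 (Invariants).** *Every index satisfies the following.*

*(a) Between calls, it represents a search forest with the prescribed leaves.*

*(b) The inner nodes of this forest have distinct names. For every name, there is at most one period in which a node of that name is hit by the keys accessed in that period.*

*(c) Every inner node has a description of $O(\log N)$ bits, its* handle, *which gives its interval and its name $(v,s)$. Its children can be computed from the handle and the children of $v$.*

We prove the lemma after describing the construction.

### 2.2 Details of the Construction

A tier-$0$ index keeps the sorted list of its items. On every call it updates the list and discards its stored nodes. It then creates a new stored node $v$ for each group of four consecutive items, where the last group may be smaller. The name of $v$ is $v$ together with the empty string.

Now let $D$ be the index of a tier-$k$ band with $k\ge1$. It consists of the indexes $D_0,\dots,D_g$ of the tier-$(k-1)$ bands inside its band, in increasing order of levels. Note that $g<F$.

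**Views.** An interval $K$ *cuts* a node $u$ if $I(u)$ meets $K$ but is not contained in $K$. A *view of $D_f$* is a triple $(u,K,\rho)$ where $u$ is an inner node of $D_f$. The view has interval $K$, *rank* $\rho$, and the level of $u$. There are two kinds of views.

- In a *full* view, $K=I(u)$ and $\rho=k-1$.
- In a *partial* view, $K$ is a nonempty proper prefix or suffix of $I(u)$, and $0\le\rho<k-1$. Every node of $D_f$ below $u$ that is cut by $K$ must be an inner node whose level lies in the same tier-$\rho$ band as that of $u$.

An *entry* is a view or an item of $D$. The leaves of $D_f$ are entries, which $D_f$ treats as opaque items. Each of them is an item of $D$ or a view of some $D_{f'}$ with $f'>f$.

A view $(u,K,\rho)$ has one child for each child $u'$ of $u$ whose interval meets $K$:

- If $u'$ is a leaf, the child is the entry $u'$ itself.
- If $u'$ is an inner node with $I(u')\subseteq K$, the child is the full view of $u'$.
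- Otherwise, the child is the partial view $(u',I(u')\cap K,\rho)$.

The forest of $D$ consists of the full views of the roots of $D_0$ and all their descendants. To name $(u,K,\rho)$, we append one symbol to the name of $u$. The symbol is $(\rho,\text{left})$ if $K$ contains $\min I(u)$, and $(\rho,\text{right})$ otherwise.

Build$(\Lambda)$ first builds $D_g$ from $\Lambda$. Then, for $f=g-1,\dots,0$, it builds $D_f$ from the full views of the roots of $D_{f+1}$.

**Splitting.** Fix $X$ and $f\ge1$, and consider the views of $D_f$ in the forest of $D$ that are hit by $X$. Such a view, of rank $\rho$, is *kept* if all of the following hold:

1. $\rho\ge1$, and exactly one of its children is hit.
2. This child is a view of $D_f$ of rank $\rho$.
3. The levels of the view and this child lie in the same tier-$(\rho-1)$ band.

All other hit views of $D_f$ are *opened*. A *run* is a maximal path $z_1,\dots,z_m$ of kept views. It is followed by an opened view $z_{m+1}$ of the same rank. Write $z_j=(u_j,K_j,\rho)$, and let $K^-$ and $K^+$ be the parts of $K_1$ to the left and to the right of $K_{m+1}$. The *remainders* of the run are
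$$(u_1,K^-,\rho-1)\qquad\text{and}\qquad(u_1,K^+,\rho-1),$$
where we omit a remainder whose interval is empty.

The set $P_f$ of *pieces* consists of the remainders of all runs and the unhit children of all opened views of $D_f$.

**Lemma 3 (Splitting).** *Call the unhit children of hit views of $D_f$* hanging.

*(i) Remainders are valid partial views. The trees rooted at the pieces in $P_f$ consist of the subtrees of the hanging nodes, each unchanged and occurring once, together with new partial views of $D_f$. For every new view $(u,K',\rho')$, there is a hit view $(u,K,\rho'+1)$ with $K'\subseteq K$.*

*(ii) $|P_1|+\dots+|P_g|\le10F^2|X|$.*

*Proof.* (i) The hanging children of opened views are pieces themselves, so consider a run. The views $z_1,\dots,z_{m+1}$ are all full, all prefixes with a common right endpoint, or all suffixes with a common left endpoint. In the second case $K^+$ is empty, and in the third $K^-$ is empty.

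By symmetry, it suffices to treat a nonempty $K^-$. It is a proper prefix of $I(u_1)$ and ends just before $I(u_{m+1})$ begins. In the subtree of $u_1$, it therefore cuts only nodes among $u_1,\dots,u_m$. These are inner nodes in one tier-$(\rho-1)$ band, so the remainder is valid.

The tree of the remainder has one new view of rank $\rho-1$ for each $u_j$ that is cut, and its interval lies in $K_j$. The other children of this view come from the children of $u_j$ to the left of $u_{j+1}$. They are exactly the hanging children of $z_j$ on that side. Conversely, if $z_j$ has such a child, then $K^-$ cuts $u_1,\dots,u_j$, so the child does occur.

(ii) Fewer than $|X|$ views have two or more hit children. To count the other opened views, follow the search path of one key. Its views of $D_f$ form at most two stretches: partial views of a common rank, followed by full views.

A stretch of rank $\rho$ lies in one tier-$\rho$ band. If $\rho=0$, it is a single view. Otherwise it meets at most $F$ tier-$(\rho-1)$ bands, and a view with one hit child is opened only if it is the last view of the stretch in such a band.

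In total, at most $(1+2Fg)|X|\le2F^2|X|$ views are opened. Each has at most three unhit children and follows at most one run, so it accounts for at most five pieces. ∎

**Algorithm 1:** Advance$(X,\Lambda)$ for $D$ after access $t$.

1. *Walk:* find all views that are hit by $X$.
2. Compute $P_1,\dots,P_g$ and set $P_{g+1}=\Lambda$. Append these sets to a log.
3. Let $D_e$ be the index whose band contains $\nu(t)$. Let $X'$ list the keys accessed in the period of $D_e$ that has just ended.
4. Collect the sets $P_f$ with $f>e$ that were logged for this period, including those from step 2. Let $\Lambda'$ contain the newest of their entries for each left endpoint.
5. Call Advance$(X',\Lambda')$ on $D_e$.
6. For $f=e-1,\dots,0$, build $D_f$ from the full views of the roots of $D_{f+1}$.

Every $D_f$ is thus called exactly at its prescribed times. After an access, the walks of all tiers take place before any stored node is replaced.

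*Proof of Lemma 2.* We use induction on the tier. Tier $0$ is immediate, because its nodes are new in every period. Let $D$ have tier $k\ge1$.

**Invariant (a).** For a set $L$ of entries, let $E_f(L)$ be obtained by repeatedly replacing views of $D_f$ by their children. This preserves the number of times each key is covered.

We define sets $L_0,\dots,L_g$ for the analysis. After each call to $D_f$, let $L_f$ be its set of leaves. In step 2 of Algorithm 1, update every $L_f$ by removing its hit entries and adding $P_{f+1},\dots,P_{g+1}$. We claim that, between calls to $D$,
$$L_0\text{ is the set of leaves of }D_0,\qquad L_f=E_f(L_{f-1})\ \ (1\le f\le g),\qquad L_g\text{ is the prescribed set of items.}\tag{1}$$
This gives (a), and it holds after Build.

Assume (1) before an Advance, and let $U_f$ be the set of unhit entries of $L_f$. An entry of $U_f$ lies either in the subtree of an entry of $U_{f-1}$ or in the subtree of a hanging child of a hit view of $D_f$. By Lemma 3(i),
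$$U_f=E_f(U_{f-1}\cup P_f).$$
The sets $P_{f+1},\dots,P_{g+1}$ contain no views of $D_f$. Hence the updated sets again satisfy $L_f=E_f(L_{f-1})$. The updated $L_g$ is $U_g\cup\Lambda$, as prescribed. In particular, every $L_f$ still partitions the keys.

Every entry added to $L_f$ lies within a removed one, so the update subdivides each hit entry. When a logged entry is removed, a newer entry with the same left endpoint is therefore added. It follows that $\Lambda'$ consists exactly of the entries of $L_e$ that were added since the last call to $D_e$ and are still present. These subdivide the leaves of $D_e$ hit by $X'$.

The call in step 5 is thus valid, and by induction it makes $L_e$ the set of leaves of $D_e$. The views in $L_e,\dots,L_g$ refer to $D_{e+1},\dots,D_g$, which have not changed. Step 6 establishes the remaining equations of (1).

**Invariant (b).** Two views of the same node $u$ have the same level. Neither is an ancestor of the other, so their intervals are disjoint. At most one of them contains $\min I(u)$ and at most one contains $\max I(u)$. Together with the induction hypothesis, this shows that names are distinct.

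If a view of a node $u$ of $D_f$ is hit, then so is $u$. By induction, all hits of views with a given name therefore fall into one period of $D_f$ and concern one node $u$. For $f=0$ this is a single period of $D$, and we are done.

For $f\ge1$, the views of $D_f$ in the forest are those in the trees of $L_{f-1}$. Within a period of $D_f$, they change only as described in Lemma 3(i). Follow the view of $u$ that contains $\min I(u)$. While it is not hit, it stays unchanged. When it is hit, it either disappears for the rest of the period or is replaced by a view of smaller rank. Each symbol $(\rho,\text{left})$ is therefore hit in at most one period of $D$. The same argument with $\max I(u)$ covers $(\rho,\text{right})$.

**Invariant (c).** The handle of a stored node gives its level, its interval and its identity. The handle of $(u,K,\rho)$ is the handle of $u$ followed by $K$ and $\rho$, and there are at most $r$ such extensions. Passing an entry to an index of lower tier does not enlarge it. The children of a view are determined by $K$, $\rho$ and the children of $u$. ∎

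The *top index* is the index of tier $r$. We build it from $N$ items with single-key intervals. An access to $x$ finds the item of $x$ by the walk for $X=(x)$ and replaces it by one new item.

**Theorem 4 (Read-Once Search Trees).** *The top index answers every access correctly, and no name is visited twice by the walks of all indexes together. Each Advance of an index with first level $a$ receives at most $\varphi2^a$ items. Level $i$ has at most $\varphi2^{i-1}$ stored nodes and is replaced after every $2^i$ accesses. Each stored node has at most $c=2(2r)^r$ possible names.*

*Proof.* Correctness is invariant (a). A walk visits the inner nodes hit in one period, each once. By invariant (b), walks of the same tier never repeat a name. Walks of different tiers use strings of different lengths.

By Lemma 3(ii) and downward induction on $k$, an Advance of a tier-$k$ index with first level $a$ receives at most $(1+10(r-k)F^2)\,2^a\le\varphi2^a$ items.

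For the levels, we use downward induction on $i$. Level $h-1$ is built from $N\le\varphi2^{h-1}$ items. Any other level $i$ is built from one item per stored node of level $i+1$, hence from at most $\varphi2^i$ items. It receives one Advance before its next Build. It thus holds at most $2\varphi2^i$ items, in at most $\varphi2^{i-1}$ nodes. The bound $c$ counts the strings of length at most $r$. ∎

## 3 Online ORAM from Read-Once Search Trees

We store the levels of the index, and separately the data, in randomly permuted tables. The index consists of short records, many of which fit into a word, so we can afford to sort them. The data blocks fill whole words and are moved only by linear-cost procedures.

**Oblivious building blocks.** A *record* has $O(\log N)$ bits. We pack lists of records into *chunks* of $O(1)$ words, each holding $\Theta(w/\log N)$ records.

*Sorting.* A sorting network still sorts if each wire carries a sorted chunk and each comparator merges two chunks and splits the result in half [13, Exercise 5.3.4-38]. The AKS network [1] sorts $q$ inputs with $O(q\log q)$ comparators. Hence $n\le N^{O(1)}$ records can be sorted by a fixed sequence of
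$$O\!\left(\sigma\cdot\Bigl(1+\frac{n\log N}{w}\Bigr)\right)\text{ probes},\qquad\text{where }\sigma=\log N,\tag{2}$$
using $O(1)$ private words. Removing dummies, keeping the newest record for each key, and joining two lists on a key each take $O(1)$ sorts and scans.

*Random permutations.* To permute $n$ records, we sort them by independent random numbers of $2\lceil\log n\rceil+1$ bits, and we start over if two numbers are equal. The expected number of attempts is at most two. By symmetry, the result is exactly uniform and independent of the number of attempts.

*Interspersing.* Reusing the randomness of unread entries is an idea of Patel et al. [16]. We use it through the procedure Intersperse of Asharov et al.

**Lemma 5 (Intersperse [3]).** *Given two arrays of total length $n$, with entries of $O(1)$ words in independent uniformly random orders, one can output all entries in uniformly random order. This takes $O(1)$ private words and $O(n)$ probes, which depend only on the lengths of the arrays.*

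The uniform integers that this procedure needs are drawn by rejection sampling, which makes no probes.

### 3.1 Storing the Index

All lists and logs are padded with dummies to the bounds of Lemma 3 and Theorem 4. Their lengths and locations are then functions of $t$ and the parameters.

Level $i$ is stored in an *index table*. It has $c$ cells for each of the $\varphi2^{i-1}$ nodes, one per name, and each of these cells contains the children of its node. It also has $r2^i$ dummy cells.

When the level is replaced, we number its cells and draw a fresh uniform permutation $\pi$, written out as a list. One sort moves cell $s$ to position $\pi(s)$ for every $s$. The handle of a stored node is extended by the positions of all its $c$ cells. Since $c$ is constant, handles and cells remain records. We retain the sorted list of handles and the list of dummy positions.

**Lemma 6.** *The index of a band $[a,b)$ can be run with $O((b-a)2^a)$ probes per period, plus an expected constant number of sorts and scans of $O((b-a+\varphi)2^a)$ records. No cell of an index table is read twice by the walks. All probes are fixed in advance, except for these cell reads and the repeated attempts at permuting.*

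*Proof.* For a walk, sort $X$ and join it with the list of roots, so that every key knows its root. Then scan the keys once for each level $j=a,\dots,b-1$. Keys at the same node are consecutive.

If a key is the first one at a node of level $j$, it reads the cell for the name of that node. Otherwise it reads a dummy cell reserved for this step. The content of the last real cell stays in private memory. By invariant (c), every key at a node of level $j$ can move to the correct child. For each key and level, we write down the node, its children and the chosen child, or a dummy.

During the lifetime of the table of level $j$, the walks of each tier make at most $2^j$ reads in it, so the dummies suffice. Real cells are not read twice by Theorem 4.

A forward and a backward scan of each level's output find the hit children of every visited view, and hence whether the view is kept. Next, for each key, go through its path by increasing level while remembering the start of the current run. At an opened view, the first key of that view emits its unhit children and the remainders of the preceding run. Every pair of key and level writes exactly five records, padded with dummies. All this takes $O((b-a)2^a)$ probes. One sort then reduces the output to the length given by Lemma 3(ii).

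The arguments in steps 3 and 4 of Algorithm 1 are computed by sorting fixed parts of the logs. We charge this work to $D_e$. The argument of a Build is obtained by a scan and passed on by reference, and we charge it to the tier-$0$ index that finally receives it. A tier-$0$ index updates its list and creates its table with $O(1)$ sorts and scans and one random permutation. ∎

### 3.2 Storing the Data

A *block* consists of a key and its word of data. Blocks are kept in *data tables* $0,\dots,h$, and table $i$ has $2^{i+1}$ positions.

Table $h$ is always active. At setup it holds all $N$ blocks and $N$ dummies in uniformly random order. Since the data is initially zero, it suffices to permute the keys.

For $i<h$, table $i$ is created after each access $t$ with $\nu(t)=i$ and is active for the next $2^i$ accesses. When created, it holds the blocks last accessed in $(t-2^i,t]$, padded with dummies.

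Every access reads one unread position of every active table. To create table $i<h$, we take:

- the block that has just been accessed;
- for each $j<i$, the $2^j$ unread entries of table $j$, in their present order;
- $2^i$ new dummies.

These are $2^{i+1}$ entries. We intersperse the arrays from the smallest to the largest, at a total cost of $O(2^i)$ probes. For $i=h$, the $N$ unread entries of the old table $h$ take the place of the new dummies.

A scan of the new table lists the position of every key and of every dummy. We permute the list of dummy positions uniformly at random. It has at least $2^i$ entries, and its $s$-th entry is reserved for the $s$-th access to the table.

In the index, the item of key $x$ carries the time $\tau$ of the last access to $x$, or $0$ if there was none since the clock was reset. Each copy of an item also carries a *locator*, which consists of a data table and a position. The index copies locators but never inspects them.

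**Algorithm 2:** Access to key $x$.

1. Increment $t$. Perform the walk of the top index for $x$, and obtain a locator.
2. In every active data table, read one position and mark it as read. Use the locator if it refers to this table, and the reserved dummy otherwise.
3. Apply the operation to the block of $x$ and report the answer.
4. Create data table $i=\nu(t)$.
5. If $t<N$, complete the Advance of the top index with the new item $(x,t)$. Just before level $i$ forms its new nodes, join its item list with the key positions of data table $i$. Give every item with $\tau>t-2^i$ its new locator.
6. If $t=N$, build the top index from the key positions of data table $h$, with all time-stamps $0$. Reset $t$ to $0$.

**Lemma 7 (Locators).** *At the end of every access, every copy of a current item $(x,\tau)$ in an index table has the correct locator.*

*Proof.* This holds after a Build of the top index. We continue by induction on $t<N$. Let $i=\nu(t)$, and call a current item *old* if $\tau\le t-2^i$. The block of an old item has not moved during $(t-2^i,t]$, because the data tables dissolved in this interval hold only blocks accessed in it.

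Index tables of levels greater than $i$ were created no later than time $t-2^i$. Their current items are old, so their locators remain correct. Levels smaller than $i$ have just been built from views and contain no items of the top index.

At level $i$, step 5 sets the locator of every current item that is not old. An old item has one of two origins. It may stem from the initial list of level $h-1$, and then its locator is still correct. Otherwise it arrived in the argument of Advance. By step 4 of Algorithm 1 and induction over the tiers, everything in this argument was produced during $(t-2^i,t]$. The item was therefore copied from an index table by a walk in this interval. Its locator was correct at the end of the preceding access, and the block has not moved since. ∎

### 3.3 Analysis

**Theorem 8 (Optimal Online ORAM).** *For every constant $\varepsilon>0$, there is a perfectly secure online ORAM with $O(1)$ private words and overhead*
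$$O\!\left(\log N+\frac{\log^{3+\varepsilon}N}{w}\right).$$
*It uses $O(N+N\log^{1+\varepsilon}N/w)$ words of memory. For $w\ge\log^{2+\varepsilon}N$, the space is linear and the overhead is $O(\log N)$, which is optimal.*

*Proof.* Choose $r=\lceil2/\varepsilon\rceil$, so that $\varphi=O(\log^\varepsilon N)$. By Theorem 4 and Lemma 7, every answer is correct for every outcome of the coins.

**Overhead.** The bands of one tier are disjoint. Summing over all bands $[a,b)$ of all tiers, we therefore have
$$\sum(b-a)=O(h),\qquad\sum1=O(h),\qquad\sum2^{-a}=O(1).$$
By Lemma 6 and (2), the expected cost of the index per access is
$$\sum_{[a,b)}O\!\left(b-a+\frac{\sigma}{2^a}+\frac{\sigma(b-a+\varphi)\log N}{w}\right)=O\!\left(\log N+\sigma+\frac{\sigma\log^{2+\varepsilon}N}{w}\right).\tag{3}$$
An access reads at most $h+1$ data tables. Data table $i$ is created at most once in $2^i$ accesses, with $O(2^i)$ probes and an expected constant number of sorts of $O(2^i)$ records. These costs and the amortized setup are within (3). Now set $\sigma=\log N$.

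The table and log sizes grow geometrically. They add up to $O(N)$ words and $O(\varphi N)$ records.

**Security.** Fix an operation sequence. The probe sequence is a fixed function of three things:

1. the numbers of attempts used to draw permutations;
2. the positions read in the index tables;
3. the positions read in the data tables, which also determine the probes that collect the unread entries.

The first part is independent of the operations and of the permutations drawn.

For the second part, the index never branches on a cell position or a locator. The numbers of the cells read in a table are thus determined by the keys, and they are distinct by Lemma 6. Each table has its own uniform permutation. The positions read in it are therefore a uniformly random sequence without repetition, independent of all other tables.

For the third part, label the blocks of a data table by their keys and its dummies by their places in the dummy list. We claim that when a table is created, the assignment of labels to positions is uniform. We also claim that it is independent of the other active tables and of all positions read so far.

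This is true at setup. Suppose it is true for all tables created before some point in time. The labels read from such a table are distinct and determined by the keys. Each position read is hence uniform among the unread positions, given all earlier reads. Moreover, given these reads, the unread entries of the active tables are in independent uniformly random orders.

New dummies are identical, so we may regard them as randomly ordered too. By Lemma 5, the next table is in uniformly random order. Relabeling its dummies in a fresh random order preserves this, which proves the claim.

The joint distribution of the three parts therefore depends only on the parameters and the number of operations. ∎

## 4 Larger Private Memory

The private memory enters the analysis only through the factor $\sigma$ in (2). With a private memory of polynomial size, this factor becomes constant.

**Theorem 9 (Online ORAM with Larger Private Memory).** *For all constants $\varepsilon>0$ and $0<\delta<1$, there is a perfectly secure online ORAM with $O(N^\delta)$ private words and overhead*
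$$O\!\left(\log N+\frac{\log^{2+\varepsilon}N}{w}\right).$$
*This is $O(\log^{1+\varepsilon}N)$ for $w=\Theta(\log N)$, and it is the optimal $O(\log N)$ for $w\ge\log^{1+\varepsilon}N$.*

*Proof.* Leighton's columnsort [15] sorts $pq$ elements whenever $q$ divides $p$ and $p\ge2(q-1)^2$. It uses four rounds, each of which sorts fixed disjoint groups of at most $p$ elements. After padding $n$ to a power of two, we can choose $p=O(n^{2/3})$.

For $n\le N^{O(1)}$, recursion of constant depth gives $O(1)$ rounds with groups of at most $N^\delta$ elements. Implementing each group sort by comparators yields a sorting network, so we may apply it to chunks as in Section 3. We execute all comparators of a group inside the private memory. Each round then reads and writes every chunk once, in a fixed order.

Thus (2) holds with $\sigma=O(1)$, and (3) gives the stated overhead. The proofs of correctness and security are unchanged. ∎

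## 5 Conclusion and Future Work

Once words have $\log^{2+\varepsilon}N$ bits, online ORAM with constant private memory has overhead $\Theta(\log N)$ for perfect, statistical and computational security alike. The upper bound comes from a deterministic search structure, and randomness is used only to permute tables.

**Future work.** The main case left open is $w=\Theta(\log N)$ with constant private memory, where Theorem 8 gives $O(\log^{2+\varepsilon}N)$. By (3), all but a factor of $\log^\varepsilon N$ of the remaining gap is the cost of oblivious sorting. It is also open whether this last factor can be removed, and whether our bounds can be achieved in the worst case per operation. Finally, the constants are large, both in the building blocks [1, 3] and in the number of copies per node, so a practical variant would need further ideas.
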